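\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{itheorem}{Informal Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}\newcommand{\E}{\mathbb E}
\newcommand{\ball}{\mathbb B}\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dep}{dep}\DeclareMathOperator{\inte}{int}

\title[Busemann functions in all directions]{Busemann functions and Gibbs measures in all directions for random walks in i.i.d.\ potentials}
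\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study directed polymers and first- and last-passage percolation on $\Z^d$, in every dimension $d\ge2$, for a class of i.i.d.\ potentials. We prove that the limiting free energy is continuously differentiable, with a logarithmic modulus. We deduce that, on one event of full probability, there are Busemann functions of every admissible slope and Gibbs measures or geodesic rays directed into every face of the limit shape. Conversely, every Gibbs path or geodesic ray is directed into a single face or into the boundary of the cone of directions. No curvature hypothesis is used.
\end{abstract}

\maketitle

\section{Introduction}

Directed polymers and first- and last-passage percolation (FPP and LPP) are instances of a random walk in a random potential. Paths on $\Z^d$ take steps from a finite set and are penalized by the random weights they meet. The free energy $F(x,y)$ of the paths from $x$ to $y$ grows like $\Lambda(y-x)$, for a deterministic concave function $\Lambda$. Infinite volume objects come from the limit points
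\begin{equation}\label{bus}
B(x,x')=\lim_n\,[F(x,y_n)-F(x',y_n)],\qquad |y_n|\to\infty .
\end{equation}
Such a Busemann function generates Gibbs measures on semi-infinite paths, or geodesic rays at zero temperature. The difficulty is to say where these paths go. If $y_n$ escapes in direction $\xi$, one expects $B$ to have asymptotic slope $m=\nabla\Lambda(\xi)$, and the paths to be directed into the face $\cF_m$ on which $\Lambda(\zeta)=m\cdot\zeta$.

Groathouse, Janjigian, and Rassoul-Agha \cite{GJR} proved a form of this for stationary potentials in all dimensions. Given a countable set of extreme points $m$ of superdifferentials of $\Lambda$, they construct shift-covariant generalized Busemann functions on an extended probability space, and Gibbs measures directed into the faces $\cF_m$. Their theorem does not cover non-extreme $m$, and its exceptional event depends on the countable set. They leave open both the construction of a process indexed by all $m$ and the question of whether all Gibbs measures and geodesics are directed into faces.

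We settle these points for i.i.d.\ potentials that satisfy Condition \ref{cond}. This condition covers directed polymers with any non-degenerate weights having all exponential moments, and FPP and LPP with, for example, uniform weights. The precise statements are Theorems \ref{main} and \ref{reg}.

\begin{itheorem}
Almost surely, for all $m$ at once, the limit points \eqref{bus} in the directions of $\cF_m$ have slope $m$ and generate Gibbs measures or geodesics directed into $\cF_m$. Every Gibbs path or geodesic ray is directed into one face or into the boundary of the cone of directions.
\end{itheorem}

\begin{itheorem}
In every dimension, $\Lambda$ is continuously differentiable in the interior of its domain, away from the origin, and its gradient has a logarithmic modulus of continuity.
\end{itheorem}

In particular, standard FPP on $\Z^d$ with uniform weights has a $C^1$ limit shape, and its geodesic tree has a continuum of ends.

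Several questions remain. We do not prove strict concavity, so a face might contain more than one direction, and we do not prove that the limit \eqref{bus} exists along full sequences. We do not treat undirected walks at positive temperature, or FPP with unbounded weights such as exponential ones.

\subsection{Methods and related work}
Newman \cite{New} showed that a uniform curvature hypothesis controls all geodesic rays at once. Damron and Hanson \cite{DH} avoided that hypothesis by averaging, one slope at a time, and \cite{GJR} builds on their method. In planar nearest-neighbor models the ordering of paths gives all slopes together; see \cite{AH,JR,JRS1,JRS3}.

Differentiability was recently obtained for planar FPP with gamma weights by OpenAI \cite{OAI}, and for planar LPP with general weights by Janjigian, Rassoul-Agha, and Sepp\"al\"ainen \cite{JRS2}. These are the results closest to Theorem \ref{reg}. As described in \cite{JRS2}, the planar argument combines thin tubes, a change of measure, path counting, and the van den Berg--Kesten inequality, and ours shares this broad scheme. Bakhtin and Dow \cite{BD} proved differentiability for polymers in continuous space by means of a shear symmetry. We know of no earlier result of this generality for lattice models in $d\ge3$ or at positive temperature.

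When $d\ge3$, a corner confines efficient paths only to a slab. Inside the slab they have many routes, and this entropy has to be controlled. We measure it by the growth of the set $\cA(s)$ of points that can be reached at a mean loss of at most $s$. A Peierls argument shows that a corner forces \emph{gains}, that is, paths that beat the linear rate by order $s$. Their probability is at least a fixed power of $|\cA(cs)|/|\cA(Cs)|$. At an extreme slope, it costs almost nothing to move sideways into a fresh slab, so gains can be spliced into any long efficient path. This limits the growth of $\cA(s)$, and the limits telescope over dyadic scales to a contradiction.

We also use the following earlier ideas. Lemma \ref{laplace} is an approximate, non-Gaussian form of Chen's convexity theorem \cite{Chen}; see also \cite{PV}. Its proof uses sequential couplings in the manner of Marton \cite{Mar}. Lemma \ref{decouple} is a comparison of the type used for covering graphs in \cite{BS}. Proposition \ref{shape} follows Alexander's method \cite{Ale}. Lemma \ref{straight} is Newman's straightness argument, run on doubly exponential scales so that a logarithmic modulus suffices.

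\subsection*{Outline of paper}
Section \ref{sec:set} defines the models and Section \ref{sec:main} states the results. Section \ref{sec:fluc} contains fluctuation estimates. Theorem \ref{reg} is proved in Section \ref{sec:reg} and Theorem \ref{main} in Section \ref{sec:proof}. The appendix proves a shape theorem with a rate.

\subsection*{Notation}
We write $|x|$ for the Euclidean norm, $\ball(r)=\{x:|x|\le r\}$, and $[a]_-=\max(-a,0)$. Positive constants $c,C$ may change from line to line. They depend only on the model and on the bound $M$, when one has been fixed; other dependence is shown by a subscript. We put $\beta^{-1}=0$ when $\beta=\infty$.

\section{Setting}\label{sec:set}

\subsection{The admissible paths}
Let $d\ge2$ and let $\cR\subset\Z^d\setminus\{0\}$ be a finite set that generates the group $\Z^d$. Paths take steps in $\cR$, and $x$ is \emph{reachable} if a path joins $0$ to $x$. Let $\cC$ be the convex cone generated by $\cR$. The model is \emph{directed} if some $\hat u\in\Z^d$ has $\hat u\cdot z\ge1$ for all $z\in\cR$. It is \emph{undirected} if $\cC=\R^d$.

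There is a reachable $x_*$ such that every lattice point of $x_*+\cC$ is reachable. Indeed, a lattice point of $\cC$ is a reachable point plus one of finitely many remainders. Write each remainder as a difference of reachable points, and let $x_*$ be the sum of the subtracted ones.

Each reachable $x$ is joined to $0$ by a path with at most $C|x|$ steps that stays within distance $C$ of the segment $[0,x]$. (In the directed case, reorder the steps by Steinitz's lemma.) We call it the \emph{straight path}.

\subsection{Random walks in random potentials}
Attach i.i.d.\ weights $V_e$ to the sites, to the directed edges, or to the undirected edges. A step uses the weight of its initial site or of its edge, and $V(\gamma)$ is the total weight used by the path $\gamma$. Fix $\beta\in(0,\infty]$ and a positive probability vector $p$ on $\cR$. Let $p(\gamma)$ be the product of $p$ over the steps of $\gamma$. Throughout the paper we assume the following.

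\begin{condition}\label{cond}
One of the following holds.
\begin{enumerate}
\item[(a)] The model is directed, $\beta<\infty$, $V_e$ is not constant, and $\E e^{a|V_e|}<\infty$ for all $a$.
\item[(b)] $\beta=\infty$. The weights lie in a bounded interval $(v_0,v_1)$, where they have a density between two positive multiples of $(v-v_0)^{\kappa-1}$ for some $\kappa>0$. The model is either directed, or undirected with $v_0\ge0$.
\end{enumerate}
\end{condition}

For $E\subset\R^d$ put
\[
F_E(x,y)=\beta^{-1}\log\sum_\gamma p(\gamma)e^{-\beta V(\gamma)}\quad(\beta<\infty),\qquad
F_E(x,y)=\max_\gamma\,[-V(\gamma)]\quad(\beta=\infty).
\]
Here $\gamma$ ranges over the self-avoiding paths from $x$ to $y$ with vertices in $E$. We omit $E$ when $E=\R^d$. Loops occur only in the undirected case, where erasing them lowers $V$. Hence $F_E(x,z)\ge F_E(x,y)+F_E(y,z)$.

For $\beta<\infty$, the polymer measure $Q_{x,y}$ gives $\gamma$ probability proportional to $p(\gamma)e^{-\beta V(\gamma)}$. A law on semi-infinite paths from $x$ is a \emph{Gibbs measure} if, given that the path visits $y$, its part before $y$ has law $Q_{x,y}$. For $\beta=\infty$, maximizing paths are \emph{geodesics}, and a \emph{geodesic ray} is a semi-infinite path whose segments are geodesics.

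In case (b), choose $a$ with $|\cR|\,\E e^{-a(V_e-v_0)}\le e^{-2}$. A union bound gives
\begin{equation}\label{long}
\P\{\text{some self-avoiding $\gamma$ from $0$ with $k\ge n$ steps has }V(\gamma)\le(v_0+1/a)k\}\le Ce^{-n}.
\end{equation}
Let $|x|\le n$ and let $E$ contain the straight path to $x$. By \eqref{long}, outside an event of probability $Ce^{-n}$, the value $F_E(0,x)$ is unchanged if paths are limited to $Cn$ steps, and so to $\ball(Cn)$. We call this \emph{localization}. In the directed case it holds surely.

\subsection{Limiting free energies}
There is a continuous, concave, positively homogeneous $\Lambda:\cC\to\R$ with $\Lambda(x)=\lim_k k^{-1}\E F(0,kx)$ for lattice points $x\in\inte\cC$; see \cite[Section 2]{GJR}. Superadditivity gives $\E F(0,x)\le\Lambda(x)$. The next result is proved in the appendix.

\begin{proposition}\label{shape}
Let $n$ be large and $|x|\le n$. If $x$ is reachable, then
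\[\P\{|F(0,x)-\E F(0,x)|\ge n^{3/4}\}\le e^{-c\sqrt n}.\]
If $x\in\Z^d\cap\inte\cC$, then $\E F(0,x+x_*)\ge\Lambda(x)-Cn^{3/4}$.
\end{proposition}

Apply this to a lattice point of $n\xi+\inte\cC$ near $n\xi$. We find that for each unit vector $\xi\in\cC$ there is a reachable $x$ with
\begin{equation}\label{near}
|x-n\xi|\le C\quad\text{and}\quad\E F(0,x)\ge n\Lambda(\xi)-Cn^{3/4}.
\end{equation}

Define
\[
\dep(m)=\min_{\xi\in\cC,\,|\xi|=1}\,[m\cdot\xi-\Lambda(\xi)],\qquad\cK=\{m\in\R^d:\dep(m)\ge0\}.
\]
The function $\dep$ is concave and $1$-Lipschitz. It is positive at a large multiple of $\hat u$ in the directed case, and at $0$ in the undirected case. The supergradients of $\Lambda$ at $\xi\ne0$ are the $m\in\cK$ with $m\cdot\xi=\Lambda(\xi)$. Thus $\partial\cK=\{\dep=0\}$ is the set of all of them. For $m\in\partial\cK$ let
\[\cF_m=\{\xi\in\cC:|\xi|=1,\ \Lambda(\xi)=m\cdot\xi\}.\]

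\section{The main result}\label{sec:main}

A sequence $y_n$ is \emph{directed into} a set if $|y_n|\to\infty$ and all limit points of $y_n/|y_n|$ lie in that set. A \emph{recovering cocycle} is a function $B:\Z^d\times\Z^d\to\R$ such that $B(x,y)+B(y,z)=B(x,z)$ and, for every $x$,
\begin{align*}
&\sum_{z\in\cR}p(z)e^{-\beta V(x,x+z)-\beta B(x,x+z)}=1&&\text{if }\beta<\infty,\\
&\min_{z\in\cR}\,[V(x,x+z)+B(x,x+z)]=0&&\text{if }\beta=\infty.
\end{align*}
Let $Q^B_x$ be the Markov chain from $x$ whose transition probabilities are the summands above. If $\beta=\infty$, let it follow any minimizing steps.

\begin{theorem}\label{main}
There is a shift-invariant event $\Omega_0$ of probability one on which the following hold.
\begin{enumerate}
\item[(a)] Let $m\in\partial\cK$ with $|m|\le M$, and let $y_n$ be directed into $\cF_m$. Then \eqref{bus} has subsequential limits. Each limit $B$ is a recovering cocycle and satisfies
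\begin{equation}\label{slope}
|B(0,x)-m\cdot x|\le C|x|(\log|x|)^{-c}\qquad\text{for }|x|\ge r_M.
\end{equation}
The finite random variable $r_M$ does not depend on $m$ or $B$.
\item[(b)] For every such $m$ and $B$ and every $x$, $Q^B_x$ is a Gibbs measure if $\beta<\infty$, and is supported on geodesic rays if $\beta=\infty$. Almost every path under $Q^B_x$ is directed into $\cF_m$.
\item[(c)] Every geodesic ray, and almost every path under any Gibbs measure, is directed either into $\cF_m$ for some $m\in\partial\cK$ or into $\partial\cC$.
\end{enumerate}
\end{theorem}

The last alternative in (c) is void in the undirected case. In the directed case it is realized by paths that use only the steps in a proper face of $\cC$. Theorem \ref{main} rests on the following.

\begin{theorem}\label{reg}
The function $\Lambda$ is continuously differentiable on $(\inte\cC)\setminus\{0\}$ and has no supergradient at nonzero points of $\partial\cC$. If $|m|\le M$, $u\ne0$, and $m\pm u\in\cK$, then
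\begin{equation}\label{modulus}
\dep(m)\ge\exp(-C|u|^{-C}).
\end{equation}
\end{theorem}

The faces $\cF_m$ therefore partition the interior directions, and the extremality hypothesis of \cite{GJR} always holds. The limit points in Theorem \ref{main} can be selected covariantly if the space is enlarged.

\begin{corollary}\label{process}
A shift-invariant extension of the probability space carries shift-covariant integrable cocycles $(B^m)_{m\in\partial\cK}$ with $\E B^m(0,x)=m\cdot x$. At every sample point and for every $m$, $B^m$ is one of the limits in Theorem \ref{main}(a).
\end{corollary}

The extension is an uncountable product, and we claim no regularity in $m$.

\begin{remark}
Independence cannot be replaced by ergodicity. Ergodic FPP can have any symmetric convex limit shape \cite{HM}, and it can have only four geodesic rays from the origin \cite{BH}.

When $d\ge3$, some hypothesis near $v_0$ is also needed. Take nearest-neighbor FPP on $\Z^3$ with $V_e\ge1$ and with $\P\{V_e=1\}$ above the planar oriented percolation threshold. Then $\Lambda(\xi)\le-|\xi|_1$ with equality at $(1,1,0)$, so $\Lambda$ is not differentiable there.
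\end{remark}

\section{Fluctuations of free energies}\label{sec:fluc}

In this section, a \emph{free energy} is a variable
\[Y=\beta^{-1}\log\sum_{\gamma\in\Pi}e^{\beta(c_\gamma-V(\gamma))},\]
or the corresponding maximum if $\beta=\infty$. Here $\Pi$ is a finite nonempty family of self-avoiding paths and the $c_\gamma$ are constants. For a random variable $Y$ let $\phi_Y(\theta)=\theta^{-1}\log\E e^{\theta Y}$ and $\phi_Y(0)=\E Y$. This function is nondecreasing.

\begin{lemma}\label{laplace}
Let $Y$ be a free energy and $\phi=\phi_Y$. If $K\ge1$, $0<\lambda\le1$, and $-K\le\theta\le\lambda$, then
\begin{equation}\label{harnack}
|\phi(\theta)-\phi(0)|\le C_K\frac{|\theta|}\lambda\,[\phi(\lambda)-\phi(0)].
\end{equation}
If all paths have at most $\ell$ steps, then $|\phi(\theta)-\phi(0)|\le C|\theta|\ell$ for $|\theta|\le1$.
\end{lemma}

\begin{proof}
Constants here may depend on $K$. List the relevant weights as $\omega_i=-V_{e_i}$, with common law $\mu$. Then $Y$ is convex in $\omega$, $0\le\partial_iY\le1$, and $\sum_i\partial_iY\le\ell$.

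Let $\P^\theta$ have density proportional to $e^{\theta Y}$. Given $\omega_{<i}$, let $q_i$ be the $\mu$-density of $\omega_i$ under $\P^\theta$, and put
\[\rho_i(t)=\E^\theta[\partial_iY\mid\omega_{<i},\,\omega_i=t],\qquad h_i=\int q_i\log q_i\,d\mu.\]
Then $q_i'=\theta\rho_iq_i$. We will define $r_i\ge0$, a function of $\omega_{<i}$, with the following properties. Norms are those of $L^2(\mu)$.
\begin{enumerate}
\item[(i)] $\|q_i-1\|\le C|\theta|r_i$ and $r_i^2\le C\int\rho_iq_i\,d\mu$.
\item[(ii)] For $0\le\eta\le1$, a point $t$ with law $q_i\mu$ can be moved randomly to a point $t''$ with law $q_i''\mu$, so that $\E[\rho_i(t)(t''-t)]\ge c\eta r_i^2$ and $\|q_i''-q_i\|\le C\eta r_i$.
\item[(iii)] Let $\rho^0_i,r^0_i$ correspond to $\theta=0$ and to any other past. There is a coupling of $t\sim q_i\mu$ and $t'\sim\mu$ with $\E[\rho_i^0(t')|t'-t|]\le Cr_i^0\sqrt{h_i}$.
\end{enumerate}

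\emph{Case (a).} Since $0\le\partial_i^2Y\le\beta\partial_iY$, we have $|\rho_i'|\le C\rho_i$. Put $r_i=\rho_i(0)$. Both $\rho_i(t)/r_i$ and $q_i(t)$ lie between $ce^{-C|t|}$ and $Ce^{C|t|}$, which gives (i).

For (ii), fix compact intervals $I,I'$ of positive $\mu$-measure with $\max I<\min I'$. If $t\in I$, resample it from $\mu(\,\cdot\mid I')$ with probability $\eta r_i$.

For (iii), the maximal coupling gives the bound
\[Cr_i^0\int e^{C|t|}|q_i-1|\,d\mu\le Cr_i^0\|\sqrt{q_i}-1\|\le Cr_i^0\sqrt{h_i}.\]

\emph{Case (b).} Write $t=-v_0-\psi(U)$ with $U$ uniform on $(0,1)$. With $\alpha=1/\kappa$, the functions $\psi$ and $U\psi'$ are comparable to $U^\alpha$. Also $c\le q_i\le C$. Put $r_i=\|U^\alpha\rho_i\|$. Recall Hardy's inequalities: the operators $g\mapsto U^{-1}\int_0^Ug$ and $g\mapsto\int_U^1g(v)\,dv/v$ are bounded on $L^2(0,1)$.

Since $|dq_i/dU|\le C|\theta|U^{\alpha-1}\rho_i$, the second of these gives (i).

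For (ii), replace $U$ by $U/2$ with probability $\eta U^\alpha\rho_i$.

For (iii), let $U$ have density $q_i$ and put $U'=\int_0^Uq_i$. Then $U'$ is uniform and comparable to $U$, and
\[|t'-t|\le C(U')^\alpha\,\Bigl|U^{-1}\int_0^U(q_i-1)\Bigr|.\]
The Cauchy--Schwarz and Hardy inequalities give the bound $Cr_i^0\|q_i-1\|\le Cr_i^0\sqrt{h_i}$.

\emph{Conclusion.} Let $\Sigma(\theta)=\sum_i\E^\theta r_i^2$. The relative entropy of $\P^\theta$ is $H=\theta^2\phi'(\theta)=\sum_i\E^\theta h_i$. By (i), $\phi'(\theta)\le C\Sigma(\theta)\le C\ell$. This proves the last claim.

Let $0\le\theta\le c_1\lambda$. Sample $\omega$ from $\P^\theta$ and apply (ii) to each coordinate, with $\eta=c_1\lambda$ and independent extra randomness. By the chain rule and convexity of entropy, the law of $\omega''$ has relative entropy at most $C\eta^2\Sigma(\theta)$. The conditional mean of $\omega_i''-\omega_i$ given $\omega$ depends only on $\omega_{\le i}$. Convexity of $Y$ therefore gives
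\[\E Y(\omega'')\ge\E^\theta Y+c\eta\Sigma(\theta)\ge\phi(\theta)+c\eta\Sigma(\theta).\]
For small $c_1$, the Gibbs variational principle yields $\phi(\lambda)\ge\phi(\theta)+c\lambda\Sigma(\theta)$. Hence
\begin{equation}\label{Sigma}
\Sigma(\theta)\le C\lambda^{-1}[\phi(\lambda)-\phi(0)]\qquad\text{for }0\le\theta\le c_1\lambda.
\end{equation}
Integrating $\phi'$ gives \eqref{harnack} in this range. For $c_1\lambda\le\theta\le\lambda$ it holds by monotonicity.

For $\theta<0$, couple $\omega\sim\P^\theta$ and $\omega'\sim\P$ one coordinate at a time, using (iii). The future of $\omega'$ is independent of the joint past. So convexity gives $\E Y-\E^\theta Y\le C\sum_i\E[r_i^0\sqrt{h_i}]$. Since $\phi(\theta)=\E^\theta Y+H/|\theta|$,
\[\phi(0)-\phi(\theta)\le\sum_i\E\bigl[Cr_i^0\sqrt{h_i}-h_i/|\theta|\bigr]\le C|\theta|\Sigma(0).\]
Now apply \eqref{Sigma}.
\end{proof}

\begin{lemma}\label{decouple}
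Let $Y$ be a free energy, and give each step of each path a label $j$. Define $Y'$ like $Y$, except that steps with label $j$ take their weights from the $j$th of a sequence of independent environments. Then $\E e^{\theta Y}\le\E e^{\theta Y'}$ for finite $\theta\in(0,\beta]$, and
\[\P\{Y\ge a\}\le\P\{Y'\ge a-b\}+e^{-\beta b}\qquad\text{for }a\in\R,\ b>0.\]
\end{lemma}

\begin{proof}
Let $\beta<\infty$ and decouple one weight at a time. No path uses this weight twice, so the partition function changes from $A+w\sum_j b_j$ to $A+\sum_j b_jw_j$. Here the $w_j$ are independent copies of $w$, and they are independent of $A,b_j\ge0$. By Jensen's inequality, the mean of any concave function does not decrease. Use the functions $Z^{\theta/\beta}$ and $\min(1,e^{-\beta a}Z)$. The case $\beta=\infty$ follows by taking limits.
\end{proof}

\begin{lemma}\label{nbu}
Let $E\subset\Z^d$ be finite, $|m|\le M$, and $\Gamma=\max_{x,y\in E}[F_E(x,y)-m\cdot(y-x)]$. Suppose $1\le H\le\sigma$, $\log|E|\le\sigma$, and $\P\{\Gamma\ge\sigma\}\le e^{-H}$. Then $\phi_\Gamma(cH/\sigma)\le C\sigma$.
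\end{lemma}

\begin{proof}
It suffices to show $\Gamma\le C(J+1)\sigma+\Xi$, with $\P\{J\ge j\}\le e^{-jH}$ and $\E e^\Xi\le C$. The claim then follows by the Cauchy--Schwarz inequality.

In the undirected case, let $J$ be the largest number of paths in $E$ that use disjoint sets of weights and each have tilted value at least $\sigma$. The tail bound is the van den Berg--Kesten inequality, which holds for general product measures \cite{AGH}. A step has tilted value at most $C$. Cutting an optimal path greedily gives $\Gamma\le(J+1)(\sigma+C)$.

In the directed case, reveal $E$ level by level in the direction $\hat u$. Stop when $\Gamma$, computed for the revealed levels, first reaches $\sigma$. Then begin afresh at the next level. Let $J$ be the number of stops. Independence gives its tail bound.

The stopping levels separate $J+1$ zones. In each zone, all tilted point-to-point free energies are less than $\sigma$. A path has at most $2J$ steps that are not inside a zone, and there are at most $(C|E|)^{2J}$ choices for these. The bound follows with $\Xi=\sum_e[V_e+\log|E|]_-$, summed over the weights in $E$.
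\end{proof}

\begin{lemma}\label{micro}
If $|m|\le M$ and $\dep(m)\le c$, then for every integer $k\ge1$ there is an $x$ with $\P\{F_{\ball(Ck)}(0,x)-m\cdot x\ge k\}\ge c^k$.
\end{lemma}

\begin{proof}
For each large reachable $x$, the event $F_{\ball(C|x|)}(0,x)\ge\E F(0,x)+c|x|$ has positive probability. In case (a), choose $v$ with $\P\{V_e\le v\}>0$ and $e^{-\beta v}>\E e^{-\beta V_e}$. Make all relevant weights at most $v$ and use Jensen's inequality. In case (b), make them all close to $v_0$ and use \eqref{long}.

Take $x$ from \eqref{near}, with $\xi$ attaining $\dep(m)$ and $n$ a large constant. This gives the case $k=1$. Concatenate $k$ translates and use Harris's inequality.
\end{proof}

\section{Regularity of the limiting free energy}\label{sec:reg}

The next proposition says that a chord of $\cK$ lying close to $\partial\cK$ can be extended by a fixed proportion. Given $u\ne0$, call a sign $\varsigma$ \emph{active} if $\varsigma u\cdot z>0$ for some $z\in\cR$. At least one sign is active.

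\begin{proposition}\label{key}
For each $M$ there are $\e_0,t_0\in(0,1)$ and $A\ge1$ with the following property. Let $|m|\le M$, $u\ne0$, $m\pm u\in\cK$, and $0<t\le t_0$. If
\[\dep\bigl(m-\varsigma(1+\e_0)u\bigr)\le-t\quad\text{for each active sign }\varsigma,\]
then $\dep(m)\ge t^A$.
\end{proposition}

Fix such $m,u,t$ until the proposition is proved. We may assume $\dep(m)\le t$, and then $\dep(m\pm u)\le2t$ by concavity. Since $|u\cdot z|\le m\cdot z-\Lambda(z)$ for $z\in\cR$, we have $|u|\le C$. Define
\[G_E(x,y)=F_E(x,y)-m\cdot(y-x),\qquad G^\pm_E(x,y)=G_E(x,y)\pm u\cdot(y-x).\]
Then $\E G^\pm\le0$, and so
\begin{equation}\label{corner}
\E G(0,x)\le-|u\cdot x|.
\end{equation}
Let $S(W)=\{x\in\Z^d:|u\cdot x|\le W\}$ and $S(W,\ell)=S(W)\cap\ball(\ell)$. Put
\[\cA(s)=\{x\in S(s):\E[G_{S(s)}(0,x)]_-\le s\}.\]
These sets contain $0$, and concatenation gives $\cA(s)+\cA(s')\subset\cA(s+s')$.

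A \emph{gain} of size $\sigma$, width $W$, and rarity $R$ consists of $g\in\Z^d$ and $\ell\ge1$ such that
\[\P\{G^+_D(0,g)\ge\sigma\}\ge\ell/R,\quad\text{where }D=\{y\in\ball(\ell):-W\le u\cdot y\le u\cdot g+W\}.\]
The width and the rarity of a gain can always be increased.

We use a small parameter $\e$, which is fixed at the end of the proof. Constants $c,C$ do not depend on $\e$. We put $\e_0=\e/1000$ and take $t_0$ small in terms of $\e$. Let $n=t^{-5}$ and $H_0=C_1\log n$, where $C_1$ is chosen in the next proof.

\subsection{Cheap lateral moves}

\begin{lemma}\label{moves}
There is a $W_0\in[\e^{-1},n]$ such that $\lambda:=H_0/(\e W_0)\le C$ and the following hold, with $E_0=S(2W_0,C_0n)$ for a constant $C_0$.
\begin{enumerate}
\item[(a)] For each active sign $\varsigma$ there is an $f^\varsigma\in E_0\cap\cA(3W_0)$ with $\varsigma u\cdot f^\varsigma\ge W_0$. The costs $X^\varsigma(x)=-G^\varsigma_{x+E_0}(x,x+f^\varsigma)$ satisfy
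\begin{equation}\label{cost}
\E\exp\Bigl(K\lambda\sum_{i=1}^jX^\varsigma(x_i)\Bigr)\le\exp(C_K\lambda\e W_0j)
\end{equation}
for every $K\ge1$, provided each set $x_i+E_0$ meets at most $200$ of the others.
\item[(b)] After replacing $u$ by $-u$ if necessary, the sign $+$ is active, and for each integer $k\ge1$ there is a gain of size $k\e W_0/4$, width $4W_0$, and rarity $e^{4kH_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $C_0$ so large that localization confines paths to points of $\ball(2n)$ within $\ball(C_0n/2)$. For $E=S(2W,C_0n)$, let $\Gamma_W$ be the maximum of $G^\varsigma_E(x,y)$ over $x,y\in E$ and active $\varsigma$. Let $W_0$ be the least number $W=2^j/\e$, $j\ge0$, with
\[\P\{\Gamma_W\ge\e W\}\le e^{-H_0}.\]
Put $\sigma_0=\e W_0$. Proposition \ref{shape} gives $\sigma_0\le Cn^{3/4}$. Lemma \ref{micro} gives $e^{-H_0}\ge c^{\sigma_0}$, so $\lambda\le C$ and $j\ge1$. Note that $\log|E_0|\le C\sigma_0/C_1$. No constant in this proof depends on $C_1$, which we take large.

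We prove (a) for the sign $+$. For $y\in E_0$ joined to $0$ within $E_0$, let $\phi_y$ be the function $\phi$ of $G^+_{E_0}(0,y)$. Then $\phi_y(0)\le0$. Lemma \ref{nbu}, with $H=cH_0$, gives $\phi_y(c\lambda)\le C\sigma_0$. By Lemma \ref{laplace},
\begin{equation}\label{phiy}
|\phi_y(\theta)-\phi_y(0)|\le C_K\frac{|\theta|}\lambda\bigl(\sigma_0+|\phi_y(0)|\bigr)\qquad\text{for }-K\lambda\le\theta\le c\lambda.
\end{equation}
Fix $\theta=c'\lambda$ so that the right side, with $K=1$, is at most $|\phi_y(0)|/2+\sigma_0/4000$. Since $\theta\sigma_0=c'C_1\log n$, Markov's inequality and a union bound show that, with probability more than $1/2$,
\begin{equation}\label{pieces}
G^+_{x+E_0}(x,x+y)+\beta^{-1}\log(2|E_0|)\le\phi_y(0)/2+\sigma_0/1000
\end{equation}
for all such $y$ and all $x\in\ball(C_0n)$.

By hypothesis, some unit vector $\zeta\in\cC$ has
\[0\le(m-u)\cdot\zeta-\Lambda(\zeta)\le\e_0u\cdot\zeta-t.\]
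Take $x_0$ near $n\zeta$ as in \eqref{near}. As $tn=n^{4/5}$, we have $u\cdot x_0\ge2W_0$. With probability more than $1/2$,
\begin{equation}\label{x0}
G^+_{\ball(C_0n/2)}(0,x_0)>-\e_0u\cdot x_0.
\end{equation}

Suppose that $\phi_y(0)<-\sigma_0/50$ whenever $u\cdot y\ge W_0$. Cut a path from $0$ to $x_0$ each time its $u$-coordinate has changed by at least $W_0$. If $k$ pieces raise this coordinate by at least $W_0$, then $k\ge u\cdot x_0/(4W_0)$, and there are at most $2k$ other pieces. Apply \eqref{pieces} to each piece. Its logarithmic term pays for the sum over cut points. We get
\[G^+_{\ball(C_0n/2)}(0,x_0)\le-\frac{7\sigma_0}{1000}\cdot\frac{u\cdot x_0}{4W_0}\le-\e_0u\cdot x_0,\]
contrary to \eqref{x0}. So some $f=f^+$ has $u\cdot f\ge W_0$ and $\phi_f(0)\ge-\sigma_0/50$.

By \eqref{phiy}, $\phi_f(-K\lambda)\ge-C_K\sigma_0$ for every $K$. Split the sets $x_i+E_0$ into $201$ classes of disjoint sets. H\"older's inequality then gives \eqref{cost}. It follows that $\E[-X^+(0)]_-\le C\sigma_0$, so $f\in\cA(3W_0)$. Applying \eqref{phiy} at $-\theta$ also gives $\P\{X^+(0)\le\sigma_0/25\}\ge1/2$.

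For (b), use the minimality of $W_0$ and a union bound over endpoints. For some active sign, say $+$, and some $y_1$,
\[\P\{G^+_{S(2W_0,2C_0n)}(0,y_1)\ge\sigma_0/2\}\ge e^{-2H_0}.\]
Append two moves by $f$. Then $y_2=y_1+2f$ has $u\cdot y_2\ge0$. By Harris's inequality, the resulting value is at least $\sigma_0/4$ with probability at least $e^{-3H_0}$. Repeat this $k$ times, and take $g=ky_2$ and $\ell=Ckn$.
\end{proof}

\subsection{Inserting gains}

\begin{lemma}\label{insert}
There is a constant $C_2$ with the following property. Let $W\ge4W_0$. Suppose there is a gain of width $W$, size $\sigma\ge C_2\e W$, and rarity $R\le e^{16\lambda\sigma}$. Then every $x\in\cA(W)$ satisfies $|x|\le C\max(R,RW/\sigma,nW)$.
\end{lemma}

\begin{proof}
Let $g,\ell,D$ describe the gain. We may assume $|x|\ge\max(R,2C_0nW)$. Below, $J\to\infty$ with everything else fixed, and ``likely'' means with probability tending to one.

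\emph{Step 1: lanes.} Let $\tilde u=u-(u\cdot x)x/|x|^2$. Then $\tilde u\cdot x=0$ and $|(\tilde u-u)\cdot y|\le W|y|/|x|$. By localization, $E_1=S(2W,C|x|)$ satisfies $\E G^+_{E_1}(0,x)\ge-3W$. All translates $ix+E_1$ lie in the lane
\[\cL=\{y:|\tilde u\cdot y|\le C_3W\},\]
for some $C_3\ge3$. Let $\cL_J=\bigcup_{0\le i<J}(ix+E_1)$. By the ergodic theorem, it is likely that $G^+_{\cL_J}(0,Jx)\ge-4JW$.

We have $\tilde u\cdot f^+\ge W_0/2$, and $|\tilde u\cdot y|\le3W_0$ on $E_0$. Choose $k_0\le CW/W_0$ so that $h=k_0f^+$ has $\tilde u\cdot h\ge10C_3W$. A \emph{transfer} consists of $k_0$ consecutive moves by $f^+$. Put $g'=g+2h$. The lanes $\cL+jg'$ are disjoint. For $y\in\cL$, the set $y+jg'+h+D$ lies in the gap between lanes $j$ and $j+1$.

\emph{Step 2: trials.} On each self-avoiding path $\gamma$ from $0$ to $Jx$ in $\cL_J$, choose $T=\lfloor cJ|x|/\ell\rfloor$ points $y_1=0,y_2,\dots,y_T$ in order. We require them to be more than $2\ell$ apart, with consecutive ones within $C\ell$. In the directed case take every $\lceil C\ell\rceil$th vertex. In the undirected case let $y_{i+1}$ follow the last visit to $y_i+\ball(2\ell)$.

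Start a counter at $j=0$. The trial at $y_i$ succeeds if the event defining the gain occurs when translated to $y_i+jg'+h$. After a success, increase $j$ by one. Stop after $k=\lfloor T\ell/(2R)\rfloor$ successes. Note that $k$ is comparable to $J|x|/R$.

For a fixed $\gamma$, the trials inspect disjoint sets, and each succeeds with probability at least $\ell/R$. So it is likely, uniformly in $\gamma$, that $\gamma$ belongs to the family $\Pi$ of paths with $k$ successes. This family depends only on the weights in the gaps, which are independent of the weights in the lanes. Hence it is likely that the $G^+$-free energy of $\Pi$ is at least $-5JW$.

Label each step by the current counter, and read the weights of steps with label $j$ from lane $j$. Apply Lemma \ref{decouple} conditionally on the gaps. It is likely that the resulting free energy is at least $-6JW$.

\emph{Step 3: splicing.} Let $z_0,\dots,z_{k-1}$ be the successful points of $\gamma$. Translate the part of $\gamma$ with label $j$ into lane $j$. At $z_j+jg'$, insert a transfer, the paths of the gain, and a second transfer. This produces paths from $0$ to $Jx+kg'$. When $\beta<\infty$ the construction is injective, because the trials can be read off from left to right.

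The transfers are not independent of the lanes, so we bound their cost uniformly. Since $\sum_j|z_j-z_{j-1}|\le CkR$, there are at most $(CR)^{dk}$ possible sequences $(z_j)$. For each sequence, the initial $\tilde u$-coordinates of successive transfers increase by at least $\tilde u\cdot h/2$. So each move's region meets at most $5\cdot25$ others, and \eqref{cost} applies. By a union bound, it is likely that for all sequences the total cost is at most
\[\frac{2C_K\lambda\e W_0k_0k+dk\log(CR)+k}{K\lambda}\le k\Bigl(C_K\e W+\frac{C\sigma}K\Bigr).\]
Here we used $\log R\le16\lambda\sigma$ and $\lambda\sigma\ge1$. Choose $K$, and then $C_2$, so that this is at most $k\sigma/2$.

It is therefore likely that $G^+(0,Jx+kg')\ge k\sigma/2-6JW$. By Proposition \ref{shape}, it is also likely that $G^+(0,Jx+kg')\le JW$. Thus $k\sigma\le14JW$, and $|x|\le CRW/\sigma$.
\end{proof}

Let $N(s)=\max(ns,\sup_{x\in\cA(s)}|x|)$. Apply Lemma \ref{insert} to the gain in Lemma \ref{moves}(b), with $k=\lceil4C_2W/W_0\rceil$. This shows that $\cA(s)$ is finite and that
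\begin{equation}\label{apriori}
\log|\cA(s)|\le C\log N(s)\le C\e\lambda s\qquad\text{for }s\ge W_0.
\end{equation}

\subsection{A dichotomy at each scale}

\begin{lemma}\label{dich}
Let $s\ge2^{12}W_0$ and $\nu=1+\log(|\cA(8s)|/|\cA(2^{-10}s)|)$. Then either $\dep(m)\ge1/N(s)$, or there is a gain of size $s/2$, width $s$, and rarity $N(8s)e^{C\nu}$.
\end{lemma}

\begin{proof}
Put $W=s/64$ and $r=W/16$. Since $r\ge\e^{-1}$, we have $\cR\subset\cA(r)$. By \eqref{apriori}, $\nu\le C\e\lambda s$.

\emph{Step 1: cells.} By the pigeonhole principle, there is a $z\in\cA(2r)$ for which
\[P=\cA(r)\cap(z-\cA(r))\]
has at least $|\cA(r)|^2/|\cA(2r)|$ points. Let $E=(\cA(2s)-\cA(2s))\cap S(2W)$. Ruzsa's triangle inequality $|A-A|\,|A|\le|A+A|^2$, with $A=\cA(3s)$, gives
\begin{equation}\label{ruzsa}
|E-P|\le e^{2\nu}|P|.
\end{equation}
For $p,p'\in E-P$, let $Y(p,p')$ be the $G$-free energy of all self-avoiding paths in $E$ from $p+P$ to $p'+P$. We consider only pairs for which there are such paths. By \eqref{apriori}, $Y(p,p')\le G_E(x,y)+r$, where $(x,y)$ is a maximizing pair of endpoints in these two cells.

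\emph{Step 2: attaching fixed endpoints.} For an active sign $\varsigma$, put $h=\lceil6W/W_0\rceil f^\varsigma$. Then $6W\le\varsigma u\cdot h\le14W$ and $h\in\cA(21W)$. Consider the route
\[p-h\ \to\ x-h\ \to\ x\ \to\ y\ \to\ y+h\ \to\ p'+z+h .\]
Its first and last legs have displacements in $\cA(r)$, and we confine them to the corresponding translates of $S(r)$. These slabs are disjoint from $E$. The second and fourth legs are transfers made of moves by $f^\varsigma$. The whole route lies in $p-h+S(33W)$. Writing $g=p'-p+z+2h$, we obtain
\begin{equation}\label{route}
G_{p-h+S(33W)}(p-h,p-h+g)\ge Y(p,p')-r-\Xi-X^*-2|u\cdot h|.
\end{equation}
Here $\Xi\ge0$ is the sum of the negative parts of the values of the first and last legs. Its conditional mean, given the weights in $E$, is at most $2r$. The variable $X^*\ge0$ bounds the cost of the two transfers over all $x\in p+P$ and $y\in p'+P$. By \eqref{cost} and \eqref{apriori}, $\E e^{\lambda X^*}\le e^{C\e\lambda s}$. For small $\e$, this gives
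\[\E X^*\le r\quad\text{and}\quad\P\{X^*>W\}\le e^{-\lambda W/2}.\]

Let $\Gamma=\max_{x,y\in E}G_E(x,y)$ and $H=C_4\nu$, where $C_4$ is chosen in Step 4.

\emph{Step 3: the case $\P\{\Gamma\ge s\}>e^{-H}$.} On $\{\Gamma\ge s\}$, at least $|P|^2$ pairs have $Y(p,p')\ge s$. By \eqref{ruzsa}, some fixed pair has this property with probability at least $q=e^{-H-4\nu}$.

Use \eqref{route} with the sign $+$, and note that $u\cdot g\ge2u\cdot h-4W-4r\ge0$. Given the weights in $E$, we have $\Xi\le W$ with probability at least $7/8$. Also $e^{-\lambda W/2}\le q/4$ for small $\e$. Therefore
\[\P\{G^+_{S(33W)}(0,g)\ge s-7W\}\ge q/2.\]
We have $|g|\le CN(8s)$ and $\log(1/q)\le C\log N(8s)$. So localization to $S(s,CN(8s))$ loses probability at most $q/4$. This is the required gain.

\emph{Step 4: the case $\P\{\Gamma\ge s\}\le e^{-H}$.} For small $\e$ we have $H\le s$ and $\log|E|\le s$. Lemma \ref{nbu} gives $\phi_Y(cH/s)\le Cs$ for each $Y=Y(p,p')$. By Lemma \ref{laplace}, there is a $c'$, not depending on $C_4$, such that $\theta=c'H/s$ satisfies
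\begin{equation}\label{conc}
|\phi_Y(\pm\theta)-\E Y|\le|\E Y|/4+W/8.
\end{equation}
Choose $C_4$ so that $\theta W\ge24\nu$. For small $\e$, $\theta\le\beta$.

Let $\Delta=(\cA(s)-\cA(s))\cap S(W)$. Cut a path each time its displacement since the previous cut leaves $\Delta$. This gives some complete pieces and one final incomplete piece, which may be trivial. A piece that starts in $P$ stays in $E$. We claim that, if some complete piece runs from $x\in P$ to $y\in p'+P$, then
\begin{equation}\label{loss}
Y=Y(0,p')\quad\text{satisfies}\quad\E Y\le-W/2.
\end{equation}

Suppose first that $\varsigma u\cdot(y-x)>W$ for some sign $\varsigma$, which is then active. Take expectations in \eqref{route} with this sign, and use \eqref{corner}. This gives
\[\E Y-4r-2|u\cdot h|\le-\varsigma u\cdot g\le-W+4r-2|u\cdot h|,\]
which is \eqref{loss}.

Otherwise $y-x\notin\cA(s)-\cA(s)$. If \eqref{loss} fails, then \eqref{conc} gives $\phi_Y(-\theta)\ge-W$, and so $\E[Y]_-\le2W$. By \eqref{route}, $g\in\cA(33W)$. But then
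\[y-x=(g+y-p')-(x+z+2h)\in\cA(34W)-\cA(43W),\]
a contradiction. This proves \eqref{loss}. By \eqref{conc}, these pairs satisfy $\phi_Y(\theta)\le-W/4$.

\emph{Step 5: path counting.} Let $G_k$ be the $G$-free energy of the paths from $0$ to $y$ with exactly $k$ complete pieces. A path with cut points $x_0=0,x_1,\dots,x_{k+1}=y$ is compatible with the skeleton $\mathbf p=(p_0,\dots,p_{k+1})$ if $x_i\in p_i+P$ for all $i$. Each path is compatible with exactly $|P|^{k+2}$ skeletons. Let $G_{\mathbf p}\le G_k$ be the free energy of the paths compatible with $\mathbf p$. Since $\theta\le\beta$,
\[e^{\theta G_k}\le|P|^{-k-2}\sum_{\mathbf p}e^{\theta G_{\mathbf p}}.\]
Lemma \ref{decouple}, with each piece as its own label, gives
\[\E e^{\theta G_{\mathbf p}}\le\prod_{i=0}^k\E e^{\theta Y(0,p_{i+1}-p_i)}\le e^{-k\theta W/4+C\theta s}.\]
There are at most $|P|\,|E-P|^{k+1}$ skeletons. By \eqref{ruzsa},
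\[\E e^{\theta G_k}\le e^{2\nu+C\theta s}e^{-k\theta W/8}.\]
Each piece has displacement at most $3N(s)$, so $k+1\ge|y|/(3N(s))$. Sum over $k$ and use Jensen's inequality to get
\[\E G(0,y)\le-\frac{W|y|}{24N(s)}+O(1)\qquad\text{as }|y|\to\infty.\]
Hence $\dep(m)\ge W/(24N(s))\ge1/N(s)$.
\end{proof}

\subsection{Summing over scales}

\begin{proof}[Proof of Proposition \ref{key}]
Let $l$ be a large integer, to be fixed shortly, and take $\e\le2^{-l-1}/C_2$. Put
\[s_j=2^jW_0,\qquad a_j=\log N(s_j),\qquad b_j=\log|\cA(s_j)|.\]
These sequences are nondecreasing, and $0\le b_j\le Ca_j$.

Suppose that Lemma \ref{dich} gives a gain at $s_j$. By \eqref{apriori}, its rarity is at most $e^{8\lambda s_j}$ for small $\e$. So Lemma \ref{insert} applies with $W=s_{j+l}$, and it yields
\[a_{j+l}-a_{j+3}\le C(b_{j+3}-b_{j-10})+l\log2+C.\]
If there is a gain for every $12\le j\le J$, then summing gives
\[(l-3)(a_{J+4}-a_{l+12})\le Ca_{J+4}+J(l\log2+C).\]
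The constants here do not depend on $l$. Fix $l$ so large that this implies $a_{J+4}\le2a_{l+12}+1.1J\log2$, and then fix $\e$. By \eqref{apriori}, $a_{l+12}\le C_lH_0$. So there is a constant $A_1\ge1$ such that
\begin{equation}\label{growth}
N(s_{J+1})\le n^{A_1}s_{J+1}^{1.1}.
\end{equation}
The bound also holds for $J=11$, when nothing is assumed.

Let $s=s_{j_*}$ be the first scale with $s\ge n^{10A_1}$, so that $s\le n^{11A_1}$. If $\dep(m)\ge1/s$, we are done. Otherwise, let $\xi$ attain $\dep(m)$, and take $x$ near $s^{5/4}\xi$ as in \eqref{near}. By Proposition \ref{shape} and \eqref{corner}, outside an event of probability $e^{-s^c}$,
\[G_{\ball(Cs^{5/4})}(0,x)\ge-Cs^{15/16}\quad\text{and}\quad G(y,y')\le-|u\cdot(y'-y)|+Cs^{15/16}\]
for all $y,y'$ in this ball. It follows that $|u\cdot x|\le Cs^{15/16}$, and that the paths in the ball that leave $S(s)$ have free energy at most $-s/2$. Therefore $G_{S(s)}(0,x)\ge-Cs^{15/16}$. On the exceptional event, use the straight path. We conclude that $x\in\cA(s)$, and so $N(s)\ge s^{5/4}/2$.

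This violates \eqref{growth} with $J+1=j_*$. So there is a first $j\in[12,j_*)$ at which Lemma \ref{dich} gives no gain. Then \eqref{growth} holds with $J+1=j$, and
\[\dep(m)\ge1/N(s_j)\ge n^{-14A_1}=t^{70A_1}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
Suppose $\partial\cK$ contains a segment. Its line meets $\cK$ in a segment or a ray, because $\cK$ contains no line. By concavity, $\dep$ vanishes on this set. Write it as $[m-u,m+u]$ or as $m-u+[0,\infty)u$. In the second case $u\cdot z\ge0$ for all $z\in\cR$, so only the sign $+$ is active. In both cases Proposition \ref{key} applies for small $t$ and gives $\dep(m)>0$, a contradiction. So $\cK$ is strictly convex.

The supergradients at $\xi\ne0$ form a convex subset of $\partial\cK$, so there is at most one. For a concave function this gives continuous differentiability in the interior. At $\xi\in\partial\cC$, adding an inward normal to a supergradient would give a second one. So there is none.

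For \eqref{modulus}, use Proposition \ref{key} with $M+4$ in place of $M$. By compactness and strict convexity, there is a $\tau_0>0$ such that chords with $|m|\le M+4$ and $|u|\ge1$ have $\dep(m)>\tau_0$. We may take $\tau_0$ as small as we wish.

Suppose $\dep(m)\le\tau\le\tau_0$, and put $t=(2\tau)^{1/A}$. By the proposition, one endpoint of the chord $[m-u,m+u]$ can be moved outward by $\e_0|u|$ while keeping $\dep\ge-t$ there. By concavity, $\dep\le2\tau$ at the new midpoint. Now contract the chord by the factor $1-Ct$ toward a fixed interior point of $\cK$. The result is a chord of $\cK$ with half-length at least $(1+\e_0/4)|u|$. At its midpoint, $\dep\le Ct\le\tau^{1/(2A)}$.

Repeat this with $\tau^{1/(2A)}$ in place of $\tau$, for as long as $\tau\le\tau_0$. The half-lengths grow geometrically and are less than $1$ whenever a step is made. So the midpoint moves by at most $4$ in total, and the process stops after $k\le C\log(2/|u|)$ steps. Thus $\log(1/\dep(m))\le(2A)^k\log(1/\tau_0)$, which gives \eqref{modulus}.
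\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Let $\cC_M=\{y\in(\inte\cC)\setminus\{0\}:|\nabla\Lambda(y)|\le M\}$. By Theorem \ref{reg}, the unit vectors in $\cC_M$ form a compact subset of $\inte\cC$. So $\Lambda$ is Lipschitz on a conical neighborhood of $\cC_M$.

Let $m\in\partial\cK$ with $|m|\le M$, let $z\in\cC\setminus\{0\}$, and let $\tau\le c$. Then
\begin{equation}\label{stab}
m\cdot z-\Lambda(z)\le\tau|z|\quad\Longrightarrow\quad z\in\cC_{M+1}\ \text{ and }\ |\nabla\Lambda(z)-m|\le C(\log1/\tau)^{-c}.
\end{equation}
The first conclusion follows by compactness. The second is \eqref{modulus} for the chord from $m$ to $\nabla\Lambda(z)$, since $\dep\le\tau$ at its midpoint.

By Proposition \ref{shape} and the Borel--Cantelli lemma, there is a shift-invariant event $\Omega_0$ of probability one on which the following holds for each $M$ and all large $n$. For $|x|,|y|\le n$ with $y-x\in\cC$,
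\begin{equation}\label{as}
\begin{aligned}
F(x,y)&\le\Lambda(y-x)+Cn^{3/4},\\
F(x,y)&\ge\Lambda(y-x)-Cn^{3/4}\qquad\text{if }y-x\in\cC_M\text{ and }|y-x|\ge C.
\end{aligned}
\end{equation}
In case (b) we also require that all weights lie in $(v_0,v_1)$. Fix an environment in $\Omega_0$.

Call a path from $x$ \emph{$r$-efficient} if
\[F(x,z)+F(z,y)\ge F(x,y)-|y-x|^{3/4}\]
whenever it visits $z$ before $y$ and $|y-x|\ge r$. Geodesics are efficient. Under a polymer measure or a Gibbs measure from $x$, the probability of visiting $z$ and then $y$ is at most $e^{\beta[F(x,z)+F(z,y)-F(x,y)]}$. By a union bound, the path is $r$-efficient with probability at least $1-Ce^{-cr^{3/4}}$.

\begin{lemma}\label{straight}
Let $r$ be large, depending on $M$ and the environment, and let $|x|\le r$. Consider an $r$-efficient path from $x$, which is a geodesic if $\beta=\infty$. Suppose it visits $z$ before $y$, with $|z-x|\ge r$, $|y-x|\ge r$, and $y-x\in\cC_M$. Then $z-x\in\cC_{M+1}$ and
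\[|\nabla\Lambda(z-x)-\nabla\Lambda(y-x)|\le C(\log r)^{-c}.\]
\end{lemma}

\begin{proof}
We have $|z-x|\le C|y-x|$. This is clear in the directed case. In the undirected case it follows from $-C|y-x|\le F(x,y)\le F(x,z)\le-c|z-x|$.

Let $m=\nabla\Lambda(y-x)$. Efficiency and \eqref{as} give
\[m\cdot(z-x)-\Lambda(z-x)\le C|y-x|^{3/4}.\]
If $|z-x|\ge|y-x|^{9/10}$, then \eqref{stab} shows that the two gradients differ by at most $C(\log|y-x|)^{-c}$.

In general, walk back along the path from $y_0=y$. While $|z-x|<|y_i-x|^{9/10}$, choose $y_{i+1}$ between $z$ and $y_i$ with
\[0\le|y_{i+1}-x|-|y_i-x|^{9/10}\le C.\]
Apply the previous estimate, with $M+1$ in place of $M$, to each consecutive pair and finally to $z$. The numbers $\log|y_i-x|$ decrease geometrically and remain at least $\log r$. So the changes in the gradient add up to at most $C(\log r)^{-c}$. In particular, by induction, the gradients stay bounded by $M+1$.
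\end{proof}

\begin{lemma}\label{linear}
Let $|x|$ be large, depending on $M$ and the environment. For all $y\in\cC_M$ with $|y|\ge2|x|^{5/4}$,
\[|F(0,y)-F(x,y)-\nabla\Lambda(y)\cdot x|\le C|x|(\log|x|)^{-c}.\]
\end{lemma}

\begin{proof}
Let $r=|x|^{5/4}$, $m=\nabla\Lambda(y)$, and $\{a,b\}=\{0,x\}$. By \eqref{stab}, $\nabla\Lambda(y-a)$ is within $C(\log r)^{-c}$ of $m$.

Apply Lemma \ref{straight} to a path from $a$ to $y$, sampled from $Q_{a,y}$ or taken to be a geodesic. Its first exit point from $a+\ball(r)$ takes at most $Cr^d$ values. So there is a $z$ with $r\le|z-a|\le r+C$ such that
\[|\nabla\Lambda(z-a)-m|\le C(\log r)^{-c}\quad\text{and}\quad F(a,z)+F(z,y)\ge F(a,y)-C\log r.\]
By \eqref{stab}, the same gradient bound holds at $z-b$. Superadditivity, \eqref{as}, and concavity give
\begin{align*}
F(b,y)-F(a,y)&\ge F(b,z)-F(a,z)-C\log r\\
&\ge\nabla\Lambda(z-b)\cdot(a-b)-Cr^{3/4}.
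\end{align*}
Since $r^{3/4}=|x|^{15/16}$, the two choices of $(a,b)$ give the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) We have $\nabla\Lambda(y_n)\to m$. So Lemma \ref{linear} bounds $F(0,y_n)-F(x,y_n)$ for each large $x$, and gives \eqref{slope} for any limit. For the remaining $x$, fix $z\in\cR$ and a large $k$, and use
\[F(x,x+kz)+F(x+kz,y_n)\le F(x,y_n)\le F(x-kz,y_n)-F(x-kz,x).\]
A diagonal argument now gives subsequential limits, and they are cocycles. Recovery is the limit of the decomposition of $F(x,y_n)$ according to the first step.

(b) Let $\beta<\infty$. Under $Q^B_x$, an initial segment $\gamma$ ending at $y$ has probability $p(\gamma)e^{-\beta V(\gamma)-\beta B(x,y)}$. Hence $Q^B_x$ is a Gibbs measure, and it visits $y$ with probability $e^{\beta[F(x,y)-B(x,y)]}$. Fix a neighborhood of $\cF_m$. By \eqref{slope} and \eqref{as}, there is a $\delta>0$ such that
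\[F(x,y)-B(x,y)\le-\delta|y|\]
for all large $y$ whose direction is outside this neighborhood. By the Borel--Cantelli lemma, the path visits only finitely many such points.

Let $\beta=\infty$. Every path from $x$ to $y$ has $-V(\gamma)\le B(x,y)$, with equality if it follows minimizing steps. Such a path is therefore a geodesic. It has no loops, since weights are positive in the undirected case. Along it $F(x,y)=B(x,y)$, so the same inequality proves directedness.

(c) Geodesic rays, and almost all Gibbs paths, are $r$-efficient for all large $r$. Suppose such a path from $x$ has a limit direction $\xi\in\inte\cC$. Apply Lemma \ref{straight}, letting $y$ tend to infinity along the path in direction $\xi$. It shows that $\nabla\Lambda(z-x)\to\nabla\Lambda(\xi)$ as $z$ runs through the whole path. So all limit directions lie in $\cF_{\nabla\Lambda(\xi)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{process}]
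Let $\mathcal B_m(\omega)$ be the set of limits in Theorem \ref{main}(a) for the environment $\omega\in\Omega_0$. It is a nonempty, shift-covariant, random compact set in the product topology. Choose a measurable element of it for each $m$. Translate the environment and all these elements by a uniform point of a box of side $k$.

For any countable set of slopes, the resulting joint laws are tight, because $\omega$ has law $\P$ and the sets $\mathcal B_m(\omega)$ are compact. Take limits as $k\to\infty$ along one fixed ultrafilter. The limits are consistent and shift-invariant. Since the law of $\omega$ is fixed, the convergence extends to bounded test functions that are measurable in $\omega$ and continuous in the other variables. Hence $B^m\in\mathcal B_m(\omega)$ almost surely, for each $m$.

Kolmogorov's theorem gives a law for the whole family. Every measurable set depends on countably many coordinates. So the set on which $B^m\in\mathcal B_m(\omega)$ for all $m$ has outer measure one, and we restrict to it.

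Finally, $B^m(0,z)\ge F(0,z)$ for $z\in\cR$, and the right side is integrable. The ergodic theorem and \eqref{slope} then give $\E B^m(0,z)=m\cdot z$.
\end{proof}

\appendix
\section{A shape theorem with a rate}

\begin{proof}[Proof of Proposition \ref{shape}]
By localization, we may restrict to paths with at most $Cn$ steps. This changes the mean by $O(1)$. The concentration bound then follows from the last claim of Lemma \ref{laplace}, with $\theta=\pm cn^{-1/4}$.

For the bound on the mean, let $\ell=\lceil n^{2/3}\rceil$ and $\theta=\ell^{-1/2}$. Let $J$ be large, and localize $F(0,Jx)$ to paths with at most $k\ell$ steps, where $k=\lceil CJn/\ell\rceil$. Cut each path into $k$ pieces of at most $\ell$ steps, allowing trivial pieces. There are at most $(C\ell)^{dk}$ sequences $(y_i)$ of displacements. Lemmas \ref{decouple} and \ref{laplace} and Jensen's inequality give
\[\E F(0,Jx)\le\max_{(y_i)}\sum_{i=1}^k\E F(0,y_i)+Ck\sqrt\ell\log\ell .\]
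Divide by $J$ and let $J\to\infty$ along a subsequence. We obtain numbers $\alpha_y\ge0$, indexed by the reachable $y\in\ball(C\ell)$, such that
\[\sum_y\alpha_yy=x\quad\text{and}\quad\sum_y\alpha_y\E F(0,y)\ge\Lambda(x)-Cn^{2/3}\log n.\]
By Carath\'eodory's theorem, we may assume that at most $d+1$ of them are nonzero. The remainder $w=x-\sum_y\lfloor\alpha_y\rfloor y$ is a lattice point of $\cC\cap\ball(C\ell)$, so $w+x_*$ is reachable. Superadditivity and the bound $|\E F(0,y)|\le C|y|$ now give
\[\E F(0,x+x_*)\ge\Lambda(x)-Cn^{2/3}\log n-C\ell.\qedhere\]
\end{proof}

\end{document}
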